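\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{citethm}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}

\title{Quantum cluster monomials on surfaces are webs}
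\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every quantum cluster monomial for the $\SL_3$ skein algebra of an unpunctured marked surface is a single non-elliptic web. This proves a conjecture of Ishibashi and Yuasa, the quantum surface form of a conjecture of Fomin and Pylyavskyy.
\end{abstract}

\noindent\textbf{Keywords:} skein algebra $|$ cluster algebra $|$ web $|$ canonical basis

\medskip

Functions on the space of local systems over a surface can be produced by drawing graphs on the surface, or by the recursion called mutation. For $\SL_2$, mutation produces only arcs. For $\SL_3$ the recursion is wild, and nothing in its definition suggests that the output can be drawn. We prove that the output is always one graph without crossings, on surfaces of any genus and for a generic quantum parameter.

\section{Introduction}

A \emph{marked surface} $\Sigma$ will be a compact connected oriented surface with nonempty boundary and finitely many marked points. All marked points lie on the boundary, each boundary component has at least one, and a disk has at least three.

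Thurston \cite{Th} compared three bases of the $\SL_2$ skein algebra, the bangles, bands and bracelets, and proved that the last is positive at $q=1$. They have since been identified with the generic, triangular and theta bases of the cluster algebra \cite{GLaS,QS,MQ}. The comparison starts from the fact that the cluster monomials, which all three bases share, are crossingless diagrams. For $\SL_2$ this holds because every seed is a triangulation.

From now on $\Sk_q(\Sigma)$ is the $\SL_3$ skein algebra of Frohman--Sikora \cite{FS} and Ishibashi--Yuasa \cite{IY}. It has a basis of crossingless trivalent graphs, the \emph{basis webs}, going back to Kuperberg \cite{Ku}. Its skew field of fractions carries a quantization of the cluster structure of Fock and Goncharov \cite{FG}. Apart from a few small cases, this structure has infinite mutation type, and most seeds do not come from triangulations.

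\begin{theorem}\label{thm:main}
On any marked surface, every quantum cluster monomial is a basis web.
\end{theorem}

\begin{corollary}\label{cor:compat}
Two quantum cluster variables lie in a common cluster if and only if their product is a power of $q^{1/2}$ times a basis web.
\end{corollary}

Theorem~\ref{thm:main} is Conjecture~4 of \cite{IY}. The statements at $q=1$ were proposed, for closely related cluster structures, by Fomin and Pylyavskyy, on the disk \cite[Section~9]{FP16} and then on surfaces \cite{FP14}. Earlier evidence includes the Grassmannian $\Gr(3,9)$ \cite{Fr} and computations in low degree \cite{BCG}. The known theorems placing cluster monomials in canonical bases do not apply directly, since the web basis is not dual canonical \cite{KK}. On the other hand, quantum cluster monomials are theta functions, and these have positive structure constants \cite{DM}. So Theorem~\ref{thm:main} gives pictures for the part of the $\SL_3$ theta basis that corresponds to arcs.

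The topological core of the proof is a statement with no clusters in it. A \emph{vector web} is one whose ends all carry vectors. Compatibility (Def.~\ref{def:eps}) is a condition on pairs of webs in a disk.

\begin{theorem}\label{thm:cover}
Let $\cU$ be a $\pi_1(\Sigma)$-invariant family of finite vector basis webs in the universal cover, with finitely many orbits. Suppose any two members, equal or not, are compatible. Then at $q=1$ every product of projections of members of $\cU$ is a basis web on $\Sigma$.
\end{theorem}

We first express a web in a disk as the generic value of a constructible function on a variety of flags. This matches disk webs with Lusztig's dual semicanonical basis, a possibility raised in \cite{FP16}. We include a proof because we need the construction, which shows that compatibility is local. Locality lets us multiply webs one at a time on a large finite cover. We return to $\Sigma$ by a congruence modulo a large prime, of the kind Murasugi used for periodic links \cite{Mu}. The congruence keeps track of $q$, and a second use of it gives the quantum statement.

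\subsection{Extensions and future work}

We do not treat punctures, or the cluster structures of \cite{FP14,FP16} with mixed signatures. The results on bangles suggest the following.

\begin{conjecture}
At $q=1$, with the frozen variables inverted, the web basis is the generic basis on every marked surface.
\end{conjecture}

\begin{question}
Is there an operation on webs, analogous to replacing bangles by bracelets, that yields the remaining theta functions?
\end{question}

\section{Preliminaries on webs}

\begin{definition}
A \emph{diagram} is an immersed oriented graph in $\Sigma$, possibly with vertexless loops, whose interior vertices are trivalent sources or sinks and whose ends lie at marked points. Strands are ordered by height at crossings and at marked points. An end has sign $+$ if it points away from its marked point, and sign $-$ otherwise. A \emph{web} is a diagram without crossings, and a \emph{vector web} has only $+$ ends.

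Two adjacent ends form a \emph{cup}, a \emph{Y} or an \emph{H} if the face between them is a disk with $0$, $1$ or $2$ trivalent vertices. A web is \emph{non-elliptic} if it has no contractible loop and no interior disk face with $2$ or $4$ vertices. A \emph{basis web} is a non-elliptic web with no cup, Y or H at a marked point.
\end{definition}

The algebra $\Sk_q(\Sigma)$ is the $\ZZ[q^{\pm1/2}]$-span of diagrams modulo the relations in \cite[Section~2]{IY}, with stacking as product. Each relation is supported in a small disk or half-disk. A \emph{unit} is an element $\pm q^{k/2}$, and two elements \emph{$q$-commute} if their products in the two orders differ by a unit.

Let $V=\CC^3$. At $q=1$ a diagram $D$ defines a function $[D]$ of an $\SL_3$ local system together with a vector $v$ and covector $\xi$ at each marked point, where $\xi(v)=0$. The $+$ ends receive $v$, the $-$ ends receive $\xi$, and the vertices are volume forms, ordered using the orientation of $\Sigma$.

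\begin{citethm}[\cite{Ku,SW,FS,IY,IOS}]\label{thm:known}
\begin{enumerate}
\item[(a)] Basis webs, up to isotopy and reordering of parallel loops or arcs, form a basis of $\Sk_q(\Sigma)$. They are normalized to be fixed by the bar anti-involution, which reverses heights and inverts $q$.
\item[(b)] Given a triangulation, the oriented edges and one vector tripod in each triangle form a quantum seed in the skew field of fractions. The boundary edges are frozen. If there are at least two marked points, each element of $\Sk_q(\Sigma)$ is a Laurent polynomial in every seed.
\item[(c)] The map $D\mapsto[D]$ is injective on $\Sk_1(\Sigma)$. For a disk, its image spans all invariant polynomials.
\end{enumerate}
\end{citethm}

(For (c) with one marked point, add a second.) A \emph{quantum cluster monomial} is a bar-invariant monomial with nonnegative exponents in the variables of one seed.

As a tensor, an H is a crossing minus a cup and cap. So attaching or removing an H merely interchanges two arguments $v,\xi$ whenever they are \emph{incident}, that is, $\xi(v)=0$.

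Let $\Sigma^+$ be $\Sigma$ with each marked point doubled. The two copies carry vectors $v,w$, and we put $\xi=v\wedge w$.

\begin{lemma}\label{lem:double}
For each basis web $W$ on $\Sigma$ there is a vector basis web $W^+$ on $\Sigma^+$ with the same function. After an isotopy, they differ only near the marked points.
\end{lemma}

\begin{proof}
Interchange adjacent ends of opposite sign by removing an H if they form one, and attaching an H otherwise. They never form a cup, as the function is nonzero, so the web stays non-elliptic. In this way bring a $-$ end to the last position, attach a fork to it, and send the second prong to $w$. Repeat until no $-$ end remains. The result is nonzero, so it has no Y at a marked point.
\end{proof}

By linear independence, any vector basis web on $\Sigma^+$ whose function comes from $\Sk_1(\Sigma)\otimes\CC$ has the form $W^+$.

\begin{definition}
In a disk, a \emph{leg} is an end that is alone at its marked point, and a \emph{gap} is a boundary interval between marked points. A \emph{disk web} is a basis web in a disk, with any number of marked points, whose $-$ ends are all legs. The \emph{distance} $d_W(z,z')$ between gaps is the least number of times an arc joining them crosses $W$. An arc attaining it is \emph{shortest}.
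\end{definition}

We number the marked points starting from a base gap. Attaching a fork to each $-$ leg makes $[W]$ an invariant of vectors $v_1,\dots,v_m$, that is, an element of the coordinate ring of $\Gr(3,m)$. For adjacent legs $v,\xi$, the multiples of $\xi(v)$ are spanned by disk webs with a cup there. This gives:
\begin{equation}\label{eq:cup}
\text{Disk webs without that cup that agree on incident pairs are equal.}
\end{equation}

Give a boundary face with $k$ vertices the \emph{curvature} $3-k$. By Euler's formula, a non-elliptic web in a disk has no closed component. If it is connected and all ends are legs, then
\begin{equation}\label{eq:curv}
\text{its boundary faces have total curvature at least }6.
\end{equation}
Arguments of this type go back to \cite{Ku}; see also \cite{FKK}. Call a boundary interval \emph{convex} if, for any run of consecutive legs on it belonging to one component, the faces between them have total curvature at most $1$.

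\begin{lemma}\label{lem:peel}
A shortest arc is convex for the web on either side. Suppose the boundary of a non-elliptic web, all of whose ends are legs, is divided into intervals $I$ and $J$, with $I$ convex. Then the web consists of arcs from $I$ to $J$, or has a cup, Y or H on $J$.
\end{lemma}

\begin{proof}
A run of curvature at least $2$ contains a cup, a Y, or faces with $2,3,\dots,3,2$ vertices. Pushing an arc across a cup or Y shortens it. Pushing it across an H preserves its length and removes a vertex from the next face, so the third case leads to a Y. This proves the first claim.

If some component has all its legs on one interval, take an innermost one. By \eqref{eq:curv}, the faces between its legs have total curvature at least $3$. So the interval is $J$ and we are done. Otherwise each component meets both intervals in consecutive legs. If a component has a vertex, its two side faces contribute at most $4$ and its faces on $I$ at most $1$. Some face on $J$ then has positive curvature.
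\end{proof}

A \emph{straight cut} is an arc between gaps such that all the edges crossing it do so in the same direction, and no two consecutive ones form a Y on either side.

\begin{lemma}\label{lem:straight}
Let $W$ be a connected disk web whose ends are legs. Every edge joining two trivalent vertices is crossed by a straight cut.
\end{lemma}

\begin{proof}
Extend a transversal to the edge in both directions. Cross each interior face leaving exactly three vertices on the left, hence an odd number, at least three, on the right. Stop at boundary faces. If the path visited a face twice, it would enclose a connected web with at most one boundary face of positive curvature, contrary to \eqref{eq:curv}.
\end{proof}

\begin{lemma}\label{lem:distance}
If disk webs satisfy $[X]=[U][W]$, then $d_X=d_U+d_W$.
\end{lemma}

\begin{proof}
Apply $\mathrm{diag}(t,1,t^{-1})$ to the arguments between two gaps. It is enough to show that the degree of $[W]$ in $t$ is their distance. Moving the matrix onto a shortest arc gives the upper bound. The bound is attained by the lexicographically leading monomial, read from the first gap. Its partial weights are the minimal cut weights \cite{KK}, and it survives when ends share a marked point \cite{BDG}.
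\end{proof}

\begin{lemma}\label{lem:cone}
Suppose two adjacent legs of a disk web $W$ have opposite signs and form no cup or H. Let $o$ be the gap between them, and let $HW$ be the result of attaching an H. Then $d_{HW}(z,o)\ge d_W(z,o)$ for all gaps $z$, with strict inequality for some $z$.
\end{lemma}

\begin{proof}
Let $A,B$ be the gaps next to $o$. For $z\ne o$,
\[
d_{HW}(z,o)=1+\min\{d_W(z,A),\,d_W(z,o),\,d_W(z,B)\},
\]
which gives the inequality. Suppose it is never strict. Then each gap is reached from $o$ by a shortest arc that starts by crossing one of the two legs. Going around from $A$ to $B$, we find neighboring gaps reached by arcs $\gamma,\gamma'$ that start across different legs. Exchanging segments makes these arcs disjoint.

Consider the web between $\gamma$ and $\gamma'$. The interval $I=\gamma\cup\gamma'$ is convex: each arc contributes at most $1$, and a face at $o$ contributes at most $-1$. The remaining interval contains only one marked point, so it has no cup, Y or H. By Lemma~\ref{lem:peel}, both legs run directly to that marked point. This is impossible, since their signs differ.
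\end{proof}

\section{Webs and flags}\label{sec:flags}

Let $R=\CC[x]/(x^3)$ and $J_j=\CC[x]/(x^j)$ for $j=1,2$. Free $R$-modules are both projective and injective. A \emph{flag} in an $R$-module $Y$ is a chain
\[
M=(0=M_0\subseteq M_1\subseteq\dots\subseteq M_m=Y),\qquad xM_i\subseteq M_{i-1}.
\]
Its \emph{type} $d$ has entries $d_i=\dim M_i/M_{i-1}$. By Spaltenstein \cite{Sp}, the variety of flags of type $d$ is empty or has pure dimension
\begin{equation}\label{eq:dim}
\tfrac12(\dim\End_RY-d\cdot d).
\end{equation}

Let $\cC_m(Y)$ be the space of constructible functions on flags of all types. It is a locally finite $\gl_m$-module \cite{Na}. The Chevalley generators $E_i,F_i$ change $\dim M_i$ by $\pm1$, by integration against Euler characteristic.

For $Y=R^r$ the highest weight is $(r,r,r,0,\dots)$, and there is exactly one flag of this type. So there is a unique equivariant map from $\cC_m(R^r)$ to invariants of $m$ vectors that sends the point mass at this flag to $\det(v_1,v_2,v_3)^r$. Write $\varphi_M$ for the image of the point mass $\delta_M$. The map is then $f\mapsto\int f\varphi\,d\chi$.

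For $m\ge6$, the spaces $\ker x^i/x^{m-i}R^r$, with the maps induced by $1$ and $x$, form a projective module over the preprojective algebra of type $A_{m-1}$. Flags are its submodules, and $\varphi_M$ is Lusztig's function of the quotient module. In this language we use the following known facts.

\begin{citethm}[\cite{Lu,GLS05,GLS08}]\label{thm:gls}
The generic values $\rho_Z$ of $\varphi$ on the irreducible components $Z$ of the flag varieties of the modules $R^r$ form a basis of the invariants. We have $\varphi_{M\oplus M'}=\varphi_M\varphi_{M'}$. The variables of any cluster of $\Gr(3,m)$ are the functions of flags all of whose direct sums have open orbits under automorphisms of the ambient module.
\end{citethm}

The last statement is the rigidity of the corresponding preprojective modules. We also need three elementary facts.
\begin{itemize}
\item[(F1)] Setting $v_{i+1}=v_i$ in $\varphi_M$ gives the function of the chain with $M_i$ omitted if that chain is a flag, and $0$ otherwise. Indeed, this substitution is the top divided power of $E_i$. Repeated terms in a flag correspond to unused vectors.
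\item[(F2)] If $x^j\ne0$ on $M_l/M_k$, then $\varphi_M$ vanishes whenever $v_{k+1},\dots,v_l$ span a space of dimension at most $j$. Indeed, $M_l/M_k$ has no flag with $j$ steps, so the $\gl_{l-k}$-module generated by $\varphi_M$ has no weight supported on $j$ indices.
\item[(F3)] A free summand of $M_l/M_k$ splits off from the chain obtained by omitting the terms between $M_k$ and $M_l$. To see this, lift it to $M_l$ and choose a retraction defined on $R^r/M_k$.
\end{itemize}

Fix $j\in\{1,2\}$, and put $Y_0=J_j^a$ and $Y=Y_0\oplus R^c$. A \emph{frame} $O$ is a chain of submodules of a free module that satisfies the flag condition except at one step, which is identified with $Y$. A flag $F$ in $Y$ fills this step to give a flag $O(F)$. By (F3), $O\cong O_0\oplus R^c$, where the special step of $O_0$ is $Y_0$.

Fill $O_0$ with a generic filtration having $a$ steps $J_j$, each refined to its unique complete flag. Call the resulting function $\psi_O$. By (F1), its dependence on the inserted vectors is a linear form on $(\Lambda^jV)^{\otimes a}$. For $f\in\cC_l(Y)$, put
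\[
\Psi_O(f)=\int f(F)\,\varphi_{O(gF)}\,d\chi(F),\qquad g\in\Aut Y\text{ generic}.
\]

The \emph{closing frame} has $Y$ as its first step and quotient $J_{3-j}^a$, filtered with steps $J_{3-j}$. For this frame, $O_0$ lies in $R^a$, and a generic filling splits as a sum of $a$ flags in $R$, because the two filtrations are opposite. So $\psi_O$ is the function of $a$ nested arcs, which is a perfect pairing.

The next lemma says that generic gluing is contraction of tensors. A related connection between honeycombs and Euler characteristics of generic intersections was found by Knutson and Zinn-Justin \cite{KZJ}.

\begin{lemma}\label{lem:glue}
For each $f\in\cC_l(Y)$ there is a polynomial map $\kappa\colon V^l\to(\Lambda^jV)^{\otimes a}$ with $\Psi_O(f)=\psi_O(\kappa)$ for every frame $O$.
\end{lemma}

\begin{proof}
We may increase $l$. The maps $\Psi_O$ are $\gl_l$-equivariant; let $\cN$ be their common kernel. Call the sum of the weight spaces supported on the first three indices the \emph{short part} of a module. Since $\dim V=3$, the semisimple module $\cC_l(Y)/\cN$ is generated by its short part.

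A three-step flag in $Y$ amounts to a pair of nested subspaces of $\CC^a$. These flags therefore form projective homogeneous spaces for $\Aut Y$, whose homology has total rank $3^a$. On such a space $X$, Kleiman transversality and \cite[Theorem~1.2]{Sch} give, for generic $g$,
\[
\int f\cdot(h\circ g)\,d\chi=\deg\bigl(c(TX)^{-1}\cap(c_*f\cdot c_*h)\bigr),
\]
where $c_*$ is the Chern--Schwartz--MacPherson class in homology. Thus $c_*f=0$ implies $f\in\cN$. The short part of $\cC_l(Y)/\cN$ has dimension at most $3^a$.

Let $F_0$ be a flag that runs through $Y_0$ with steps $J_j$, refined as above, and then through $R^c$ in three steps. For any $g$, the submodule $gY_0$ is the graph of a map $Y_0\to R^c$. Extend this map to the quotient of the module of $O_0$ by the term just below the special step. We get an automorphism of the chain $O$ carrying $gY_0$ to $Y_0$. So $O(gF_0)$ is the direct sum of a generic filling of $O_0$ and the three-step flag in $R^c$. Hence $\Psi_O(\delta_{F_0})=\psi_O(\kappa_0)$, where for $j=1$
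\[
\kappa_0=(v_1\otimes\dots\otimes v_a)\det(v_{a+1},v_{a+2},v_{a+3})^c.
\]
For $j=2$, each tensor factor is instead a wedge of two consecutive vectors.

By equivariance, the lemma holds on the submodule generated by $\delta_{F_0}$. The closing frame shows that its image in $\cC_l(Y)/\cN$ is isomorphic to the module generated by $\kappa_0$. Substituting $v_1,v_2,v_3$ for the variables of $\kappa_0$ yields $3^a$ independent elements of the short part. So this image is everything.
\end{proof}

\begin{proposition}\label{prop:disk}
There is a bijection $W\mapsto Z_W$ from vector basis webs in the disk to components, with $[W]=\rho_{Z_W}$. Splitting a marked point into legs corresponds to refining the flag.

Suppose all ends of a disk web $W$ are legs. Let a straight cut divide it into $W_{\rm in}$ and $W_{\rm out}$, with the base gap on the side of $W_{\rm out}$, and list the cut legs of $W_{\rm in}$ last. Then a generic flag of $W$ is $(O_0\oplus R^c)(F)$. Here $O_0$ is a generic flag of $W_{\rm out}$ with the cut legs merged into one step, and $F$ is the part of a generic flag of $W_{\rm in}$ before the cut legs.
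\end{proposition}

\begin{proof}
By \eqref{eq:dim}, the complete refinements of the flags in a component form a component. Together with (F1) and $\rho_Z\ne0$, this shows that a generic flag has subquotient $J_2$ at two adjacent legs exactly when $\rho_Z$ is antisymmetric in them. We first find $Z_W$ when all ends are legs, of either sign. We induct on the number of vertices, not counting forks, and then on the number of legs.

An arc or a vector tripod is a determinant, given by $r=1$. For the covector tripod, take a generic flag in $R^2$ with three steps $J_2$. Its function is a multiple of $\det(v_1\wedge v_2,v_3\wedge v_4,v_5\wedge v_6)$. Setting $v_2=v_3$ and $v_4=v_5$ gives a flag of type $(1,2,2,1)$, which is a sum of two flags in $R$. So the multiple is $1$.

Any other web has a straight cut into smaller pieces. If it is disconnected, cut off a component; otherwise use Lemma~\ref{lem:straight}. So consider any straight cut for which $Z_{W_{\rm in}}$ and $Z_{W_{\rm out}}$ are known. Suppose it crosses $a$ edges, and let $j$ be $1$ or $2$ according as the cut legs of $W_{\rm out}$ have sign $+$ or $-$.

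Bringing the cut legs of either piece to a single marked point gives a basis web, so a nonzero function. By (F2), the subquotients at the cut legs are therefore $Y_0=J_j^a$ for $W_{\rm out}$ and $J_{3-j}^a$ for $W_{\rm in}$. A generic flag of $W_{\rm in}$ is thus the closing frame filled with a flag $F$ in some $Y=Y_0\oplus R^c$. It remains generic when $F$ is moved by a generic element of $\Aut Y$. Hence the map $\kappa$ attached to $\delta_F$ by Lemma~\ref{lem:glue} is the tensor defined by $W_{\rm in}$. For $O=O_0\oplus R^c$ as in the statement we have $\psi_O=[W_{\rm out}]$. So $\varphi_{O(gF)}=[W]$ for generic $g$.

It remains to check that this irreducible family has full dimension. Let $b(Y)$ be the dimension of the variety of complete flags in $Y$. By \eqref{eq:dim},
\[
b(Y\oplus R^c)=b(Y)+c\dim Y+3c(c-1)/2
\]
for any module $Y$. Let $O_0$ lie in $N_0$, and put $n_0=\dim N_0$ and $y_0=\dim Y_0$. The chains $O_0$ form a family of dimension at least $b(N_0)-b(Y_0)$. Adding $R^c$ raises the dimension of the automorphism group of the module by $2cn_0+3c^2$, and that of the chain by $c(n_0+y_0)+3c^2$. So it raises the dimension of each orbit by $c(n_0-y_0)$, and by Krull--Schmidt it keeps orbits distinct. The flags $F$ fill an open set, of dimension $b(Y)$. The total is at least
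\[
b(N_0)-b(Y_0)+c(n_0-y_0)+b(Y_0\oplus R^c)=b(N_0\oplus R^c),
\]
as required.

Finally, let $W$ be any vector basis web, and split its marked points to get $\widehat W$. Since $[W]\ne0$, (F1) shows that $Z_{\widehat W}$ consists of refinements of a component with generic value $[W]$. One basis is now contained in the other, so they are equal.
\end{proof}

\section{Compatibility is local}

\begin{definition}\label{def:eps}
For flags $M$ in $R^r$ and $M'$ in $R^{r'}$, of types $d$ and $d'$, let $\hom(M,M')$ be the dimension of the space of module maps taking each $M_i$ into $M_i'$. Put
\[
\eps(M,M')=\hom(M,M')+\hom(M',M)-d\cdot d'-3rr'.
\]
For disk webs, $\eps(U,W)$ is the generic value on $Z_U\times Z_W$. They are \emph{compatible} if $\eps(U,W)=0$.
\end{definition}

Below, $U$ is always a vector web that does not use the marked points at $-$ legs of $W$. The first lemma is a form of a theorem of Crawley-Boevey and Schr\"oer \cite{CBS}.

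\begin{lemma}\label{lem:sum}
The webs $U,W$ are compatible if and only if direct sums of their generic flags are dense in a component. In that case $[U][W]=[U*W]$ for a disk web $U*W$, and $\eps(U',U*W)=\eps(U',U)+\eps(U',W)$ for all $U'$. Any two variables of one cluster of $\Gr(3,m)$ are compatible disk webs.
\end{lemma}

\begin{proof}
Consider the map $(g,M,M')\mapsto g(M\oplus M')$ on $\Aut(R^{r+r'})\times Z_U\times Z_W$. By Krull--Schmidt, its generic fiber has dimension $3r^2+3r'^2+\hom(M,M')+\hom(M',M)$. By \eqref{eq:dim}, its image has codimension $\eps(U,W)$. The rest follows from Theorem~\ref{thm:gls} and Prop.~\ref{prop:disk}.
\end{proof}

\begin{lemma}\label{lem:moves}
The following changes to $W$, at marked points not used by $U$, preserve $\eps(U,W)$:
\begin{enumerate}
\item[(a)] splitting a marked point into legs;
\item[(b)] removing a cup, Y or H at consecutively numbered legs;
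\item[(c)] moving the base gap past a leg.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ and $M'$ be generic flags of $W$ and $U$. If $M'_k=M'_l$, then $\eps(M,M')$ does not involve the terms of $M$ between $M_k$ and $M_l$. Removing a summand $R$ from $M_l/M_k$ by (F3) lowers the two $\hom$ terms by $\dim M'_l$ and $3r'-\dim M'_k$, and lowers $3rr'$ by $3r'$. So it does not change $\eps$ either. This proves (a). It also proves (b) for a cup or Y, which is cut off by a straight cut.

For an H, let $Y$ be the subquotient of $M$ at the two legs. It is not $R$, or $[W]$ would vanish on incident pairs. So $Y\cong J_1\oplus J_2$. Its complete flags form two projective lines, with generic steps $(J_1,J_2)$ and $(J_2,J_1)$. Switching from one line to the other turns $Z_W$ into a component $Z'$, without changing $\eps$. Write the functions of these two components as $\alpha(v,\xi)$ and $\beta(\xi,v)$. By (F1), $\alpha(u,u\wedge w)$ and $\beta(u\wedge w,w)$ come from the two-step flags $\ker x\subset Y$ and $xY\subset Y$. The raising operator $u\cdot\partial_w$ takes the second to the first, so
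\[
\alpha(u,u\wedge w)=\beta(u\wedge w,u).
\]
By \eqref{eq:cup}, $Z'$ is the component of $W$ with the H removed.

For (c), suppose $M'_k=0$ and $M'_l=R^{r'}$, and let $F$ be the flag induced on $Y=M_l/M_k$. Since $R^{r'}$ is projective and injective,
\[
\eps(M,M')=\hom(F,M')+\hom(M',F)-d\cdot d'-r'\dim Y.
\]
This depends only on $F$. Apply Prop.~\ref{prop:disk} to the cut across the first leg alone. Then $W_{\rm out}$ is an arc and $W_{\rm in}$ is $W$ with that leg listed last. The two webs have the same $F$.
\end{proof}

When a web is restricted to a subdisk $P$, each edge crossing a side of $P$ becomes a leg. If the base gap is outside $P$, we move it to an end of the side that separates it from $P$.

\begin{proposition}\label{prop:local}
Let $W$ be a disk web, and let $P$ be a subdisk containing $U$ whose sides are shortest arcs for $W$. Then $\eps(U,W)=\eps(U,W|_P)$. If this is zero, then replacing $W|_P$ by $U*(W|_P)$ inside $W$ gives the disk web $U*W$.
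\end{proposition}

\begin{proof}
Split the marked points outside $P$ into legs, and move the base gap. By Lemma~\ref{lem:peel}, we can reach $W|_P$ by repeatedly removing a cup, Y or H outside $P$. The sides remain shortest throughout. Lemma~\ref{lem:moves} gives the first claim.

For the second, reverse these steps. Suppose an attachment turns a disk web $X$, compatible with $U$, into another disk web. We must show that the same attachment to $U*X$ gives a disk web. This is automatic for a cup or Y. For an H, we need $U*X$ to have no cup or H at the two legs.

A cup would be a factor of $[X]$, so there is none. Suppose $U*X=HX'$. The disk webs $X'$ and $U*HX$ agree on incident pairs, so they are equal by \eqref{eq:cup}. Let $o$ be the gap between the legs. By Lemmas~\ref{lem:distance} and~\ref{lem:cone},
\[
d_{HX}(z,o)-d_X(z,o)=d_{X'}(z,o)-d_{HX'}(z,o)\le0
\]
for all $z$. This contradicts the strict inequality in Lemma~\ref{lem:cone}.

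Finally, rejoin the split marked points. This creates no Y, since $[U][W]\ne0$.
\end{proof}

\section{Covering spaces}

Let $\pi=\pi_1(\Sigma)$, and fix a base gap in the universal cover $\wt\Sigma$. A \emph{patch} is a compact disk in $\wt\Sigma$ cut out by arcs between gaps. Compatibility of finite webs in $\wt\Sigma$ is computed in any patch containing them and the base gap. Cut $\Sigma$ into a disk along arcs between gaps, and call the lifts of this disk \emph{tiles}.

Let $W$ be a vector basis web on a finite cover of $\Sigma$, with preimage $\wt W$ in $\wt\Sigma$. We can isotope $W$ so that all sides of tiles are shortest for $\wt W$. To do so, choose a metric with convex boundary in which crossing an edge costs $1$, passing near a vertex is very costly, and other motion is nearly free. The shortest representatives of the cutting arcs are simple and disjoint, because their lifts minimize length and have unlinked endpoints.

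By Prop.~\ref{prop:local}, $\eps(U,\wt W|_P)$ takes the same value on all sufficiently large patches $P$. We denote it by $\eps(U,\wt W)$. It can also be computed on any patch containing $U$ that has shortest sides.

Now let $\cU$ be as in Theorem~\ref{thm:cover}. Choose, equivariantly, a patch $P_U$ made of tiles around each $U\in\cU$. Call a finite regular cover $\Sigma'=\wt\Sigma/\Gamma$ \emph{deep} if every $P_U$ embeds in it.

\begin{proposition}\label{prop:deep}
On a deep cover, any product of projections of members of $\cU$ equals, at $q=1$, a vector basis web $W$ without loops. Moreover $\eps(U,\wt W)=0$ for all $U\in\cU$.
\end{proposition}

\begin{proof}
Start with the empty web and induct on the number of factors. Suppose $W$ is the product so far and $U$ is the next factor. Make the sides of tiles shortest, and put $P=P_U$. Then $U$ is compatible with $\wt W|_P$. Since $P$ embeds, we may replace $W|_P$ by $U*(\wt W|_P)$. This gives a web $X$ on $\Sigma'$ with $[X]=[U][W]$.

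The $\Gamma$-translates of $P$ are disjoint. So there are arbitrarily large patches $P'$, made of tiles, that contain every translate with which they share a tile. Let these translates be $g_1P,\dots,g_sP$. We pass from $\wt W|_{P'}$ to $\wt X|_{P'}$ by making the replacements one at a time.

By Prop.~\ref{prop:local}, the $i$th replacement gives a disk web, namely the product of the previous one with $g_iU$. The hypothesis on sides persists: by Lemma~\ref{lem:distance} distances do not decrease, while the number of edges crossing a side of any $g_jP$ does not change. Lemma~\ref{lem:sum} then gives
\[
\eps(U',\wt X|_{P'})=\eps(U',\wt W|_{P'})+\sum_i\eps(U',g_iU)=0
\]
for each $U'\in\cU$ once $P'$ is large. A forbidden face of $X$ would lift into some $P'$, so $X$ is a basis web. This completes the induction.

Since the patches embed, each factor is a nonzero polynomial in the vectors for every local system. The trace of an essential simple loop vanishes for some local system. So the product has no loop.
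\end{proof}

A \emph{$p$-cover} is a regular cover whose degree is a power of the prime $p$. Free groups are residually $p$, so for every $p$ there are $p$-covers in which any given patches embed.

\begin{lemma}\label{lem:cong}
Let $f\colon\Sigma'\to\Sigma$ be a $p$-cover of degree $N$ with group $G$.
\begin{enumerate}
\item[(a)] Suppose a diagram has expansion $D=\sum_Wc_W(q)\,W$ in basis webs. The coefficient of a $G$-invariant basis web $W'$ in $f^{-1}D$ is congruent modulo $p$ to $\sum c_W(q^N)$, summed over those $W$ with $f^{-1}W=W'$.
\item[(b)] On a given finite set of basis webs, $f^{-1}$ is injective once $p$ is large enough, whatever the cover.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage of a basis web is a basis web. Let $\lambda$ be the coefficient of $W'$, which is a $G$-invariant functional. A local relation $D=\sum_ka_kD_k$ lifts to $N$ relations with disjoint supports. Applying them all expands $f^{-1}D$ as a sum over functions from $G$ to the set of indices $k$. Nonconstant functions have orbits of size divisible by $p$. Therefore
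\[
\lambda(f^{-1}D)\equiv\sum_ka_k^N\,\lambda(f^{-1}D_k)\pmod p.
\]
Since $a(q)^N\equiv a(q^N)$, this proves (a).

For (b), evaluate $[f^{-1}W]$ on the pullback of an integral point, as a sum over labelings of edge segments. The same orbit count shows that the value is congruent to $[W]$ modulo $p$. Distinct basis webs take different values at some integral point, and these stay different modulo large primes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Superimpose the projections to get a diagram $D$, with expansion $\sum c_WW$ at $q=1$. Take a deep $p$-cover $f$ with $p$ large. By Prop.~\ref{prop:deep}, $f^{-1}D$ is a single basis web. By Lemma~\ref{lem:cong}, one $c_W$ is congruent to $1$ and the others to $0$. For $p$ large these congruences are equalities.
\end{proof}

The proof gives two further facts about the resulting web $W$:
\begin{equation}\label{eq:extra}
\begin{gathered}
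[f^{-1}W]=[f^{-1}D]\ \text{ for every deep $p$-cover with $p$ large},\\
\eps(U,\wt W)=0\ \text{ for all }U\in\cU.
\end{gathered}
\end{equation}
The second holds because $f^{-1}W$ is isotopic to the web of Prop.~\ref{prop:deep}, by Theorem~\ref{thm:known}.

\subsection{Lifting clusters}

Let $e_0,e_1,e_2$ be the sides of a triangle, oriented and numbered counterclockwise, with reverses $\bar e_i$. Let $c$ be the tripod. The quiver of a triangulation has, in each triangle, the arrows
\[
\alpha_i\colon\bar e_i\to c,\qquad\beta_i\colon c\to e_i,\qquad\gamma_i\colon e_i\to\bar e_{i-1}.
\]
It is covered by the quiver of the lifted triangulation of $\wt\Sigma$.

\begin{lemma}\label{lem:orbit}
Any sequence of mutations lifts to $\wt\Sigma$. That is, mutating at all lifts of each vertex in turn produces a covering of the mutated quiver.
\end{lemma}

\begin{proof}
We use a quiver with potential \cite{DWZ}, keeping the frozen vertices and composing from left to right. Let $\sigma_i\colon e_i\to\bar e_i$ be the path through the tripod of the neighboring triangle, or $0$ on the boundary. The potential is the sum of the triangles $\beta_i\gamma_i\alpha_{i-1}$ minus one square $\beta_i\sigma_i\alpha_i$ for each interior edge. Its relations are
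\[
\alpha_{i-1}\beta_i=0,\qquad\beta_i\gamma_i=\beta_{i-1}\sigma_{i-1},\qquad\gamma_i\alpha_{i-1}=\sigma_i\alpha_i.
\]
They show that all the triangles and squares based at $c$ equal one element $\omega$, and that $\omega\beta_i=\beta_i\gamma_i\alpha_{i-1}\beta_i=0$.

We claim that every cycle vanishes modulo these relations and rotation. A path of $\gamma$ arrows turns around a marked point, so it cannot close up. From any other cycle, the second relation eliminates all $\gamma$ arrows. What remains is a closed walk from triangle to triangle. If it backtracks, it contains some $\omega$ and vanishes. If it makes a turn $\alpha_{i-1}\beta_i$, it vanishes. Otherwise it always turns the other way, around a single marked point, and again cannot close up. So the potential is rigid. By \cite[Sections~6 and~8]{DWZ}, no mutation of this quiver with potential has a $2$-cycle.

Give the arrows degrees in $\pi$ using the covering. Every term of the potential has trivial degree. This property is preserved by premutation, and by the substitutions in the proof of the splitting theorem \cite[Theorem~4.6]{DWZ}, as in the graded mutation of \cite{AO}. So each $2$-cycle deleted during a mutation lifts to $2$-cycles upstairs, and no others are left. This proves the lemma.
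\end{proof}

\begin{proposition}\label{prop:classical}
At $q=1$, every cluster of $\Sigma$ is the projection of a $\pi$-invariant family of finite basis webs $U$ in $\wt\Sigma$, and the webs $U^+$ satisfy the hypotheses of Theorem~\ref{thm:cover}. Hence every cluster monomial $y$ is the function of a basis web $W(y)$.
\end{proposition}

\begin{proof}
First consider an $n$-gon, with vectors $v_1,w_1,\dots,v_n,w_n$. The seed of a triangulation consists of $5n-8$ determinants $\det(v_i,w_i,v_j)$ and $\det(v_i,v_j,v_k)$. Adjoin the $n$ determinants $\det(w_i,v_{i+1},w_{i+1})$. The resulting $6n-8$ index sets are pairwise weakly separated, so they form a cluster of $\Gr(3,2n)$ \cite{Sc,OPS}. At a mutable vertex of the polygon's seed, the faces of the plabic tiling are the triangles and squares of our potential and the fans of $\gamma$ arrows. So the arrows at that vertex agree with ours. Every seed of the polygon is therefore part of a seed of $\Gr(3,2n)$, with the same exchange relations.

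Now lift a mutation sequence by Lemma~\ref{lem:orbit}. The exchange relations upstairs project to those of $\Sigma$, so the variables do too. The lifted quivers are locally finite. Thus any finite set of lifted variables and exchange relations arises from finitely many mutations in a large polygon. By Lemma~\ref{lem:sum}, the lifted variables are pairwise compatible vector basis webs. They are invariant under $w_i\mapsto w_i+tv_i$, so they are polynomials in the $v_i$ and $v_i\wedge w_i$, and have the form $U^+$. Apply Theorem~\ref{thm:cover} to $\Sigma^+$, and then the remark after Lemma~\ref{lem:double}.
\end{proof}

\section{Quantization}

Products of webs have structure constants of both signs, so an identity at $q=1$ need not survive for general $q$. We will use commutation instead. The key input concerns only the disk.

\begin{lemma}\label{lem:key}
Let $\Sigma$ be a disk with $n$ marked points.
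\begin{enumerate}
\item[(a)] If all the variables in an exchange relation of $\Gr(3,2n)$ are functions of basis webs on $\Sigma$, then these webs satisfy the same relation in $\Sk_q(\Sigma)$, with units as coefficients.
\item[(b)] Let $U,W$ be basis webs with $[U]$ a cluster variable of $\Gr(3,2n)$. If $U^+$ and $W^+$ are compatible, then $U$ and $W$ $q$-commute.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:key}]
We use the following observation twice. Let $x$ be a variable of a quantum seed, with exchange monomials $y_\pm$. If a web $X$ satisfies
\begin{equation}\label{eq:exch}
xX=u_+y_++u_-y_-
\end{equation}
for units $u_\pm$ equal to $1$ at $q=1$, then $X$ is the mutation of $x$. This is because bar-invariance of $X$ determines the units.

Fix a sequence of mutations and a monomial in the last seed. Let $S$ be the finite set consisting of this monomial, the variables of all the seeds visited, and the exchange monomials used.

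We next choose finitely many patches. For each exchange relation used, take a patch containing all the webs in one lift of it. For each $y\in S$ and each variable of a seed containing $y$, take one lift $U$ and a large patch $P$ whose sides avoid the changes made in Lemma~\ref{lem:double}. By \eqref{eq:extra}, we may choose $P$ so that $U$ and $\wt{W(y)}|_P$ satisfy the hypotheses of Lemma~\ref{lem:key}(b). Here we use the standard fact that cluster variables and exchange relations of $\Gr(3,m)$ remain so when unused vectors are inserted. Let $f\colon\Sigma'\to\Sigma$ be a deep $p$-cover with group $G$ in which all these patches embed. We take $p$ large, and require $\Sigma'$ to have at least two marked points.

\emph{Variables on the cover.} By Lemma~\ref{lem:orbit}, our sequence lifts to $\Sigma'$. Each single exchange there takes place in an embedded patch. By induction, Lemma~\ref{lem:key}(a) and \eqref{eq:exch} show that the quantum cluster variables of the lifted seeds are the images of the webs $U$.

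\emph{Monomials on the cover.} Let $y\in S$. Let $\hat y$ be the quantum cluster monomial on $\Sigma'$ obtained by replacing each factor of $y$ with all its lifts. We claim that
\begin{equation}\label{eq:up}
f^{-1}W(y)=\hat y.
\end{equation}
This holds at $q=1$ by \eqref{eq:extra}. By Lemma~\ref{lem:key}(b), applied in the embedded patches, $f^{-1}W(y)$ $q$-commutes with each variable of the lifted seed. It is a Laurent polynomial in that seed by Theorem~\ref{thm:known}(b), and $\hat y$ is one of its monomials. So it equals $\hat yC$, where every monomial of $C$ is central. By the compatibility condition in the definition of a quantum seed, central monomials involve only frozen variables.

With the frozen variables inverted, $\Sk_q(\Sigma')$ is a free module over their quantum torus. A basis is given by the basis webs with no boundary-parallel arcs. Since $f^{-1}W(y)$ is an invertible multiple of one of these, $C$ is invertible, hence a single monomial. Its value at $q=1$ and bar-invariance force $C=1$. This proves \eqref{eq:up}.

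\emph{Descent.} Taking preimages commutes with stacking. If $y=x_1\cdots x_r$ is in $S$, then by \eqref{eq:up} the preimage of $W(x_1)\cdots W(x_r)$ is a unit times $f^{-1}W(y)$. Since $p$ is as large as we please, Lemma~\ref{lem:cong} gives
\begin{equation}\label{eq:prod}
W(x_1)\cdots W(x_r)=(\text{unit})\cdot W(y).
\end{equation}

Next consider one of the exchange relations $xx'=y_++y_-$. By \eqref{eq:up}, the preimage of $W(x)W(x')$ is a unit times the product of all the lifted exchange binomials. Expand this product as a sum over subsets of $G$. The monomials are distinct, since the exchange matrix has full rank. So $G$ permutes the terms together with their coefficients. Modulo $p$, only the two fixed terms contribute to the coefficient of an invariant web, and these are unit multiples of $\hat y_\pm=f^{-1}W(y_\pm)$. Lemma~\ref{lem:cong} now gives
\[
W(x)W(x')=u_+W(y_+)+u_-W(y_-)
\]
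for units $u_\pm$, which equal $1$ at $q=1$.

By this identity, \eqref{eq:prod} and \eqref{eq:exch}, induction along the mutation sequence shows that each $W(x)$ is the quantum cluster variable. Then \eqref{eq:prod} and bar-invariance show that each $W(y)$ is the quantum cluster monomial.
\end{proof}

It remains to prove Lemma~\ref{lem:key}. Let $\mathcal O$ be the quantum coordinate ring of $\Gr(3,m)$. After inverting one Pl\"ucker coordinate, it is a skew Laurent extension of a quantum unipotent coordinate ring, compatibly with the cluster structures \cite{GL}. We need the following facts about its dual canonical basis, whose elements we consider up to units.

\begin{citethm}\label{thm:canonical}
\begin{enumerate}
\item[(a)] \cite{Br} On multilinear invariants, this basis is the dual canonical basis of invariants in a tensor power of $V$. Merging adjacent vectors sends each basis element to a basis element or to zero, and is injective on those not sent to zero.
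\item[(b)] \cite{MPT} Non-elliptic webs whose ends are legs are classes of graded projective modules over the $\mathfrak{sl}_3$ web algebra. The dual canonical basis consists of the classes of indecomposable projectives.
\item[(c)] \cite{KKKO,KaKi} Quantum cluster monomials belong to the basis. In any seed, the Laurent expansion of a basis element has a largest and a smallest exponent in the dominance order, both with unit coefficient. Either exponent determines the element.
\end{enumerate}
\end{citethm}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We first transfer the question to $\mathcal O$, with $m=2n$. The interior skein relations are those of quantum $\mathfrak{sl}_3$. The boundary relations say that the ends at a marked point are combined by the Cartan projections $V_\lambda\otimes V_\mu\to V_{\lambda+\mu}$. So, by Kuperberg's theorem on clasped webs \cite{Ku}, $\Sk_q(\Sigma)$ embeds in the invariants of a braided tensor product of $n$ copies of $\bigoplus_\lambda V_\lambda$. Quantum $3\times2n$ matrices form a braided tensor product of $n$ copies of quantum $3\times2$ matrices. In each copy, the first column and the $2\times2$ minors generate $\bigoplus_\lambda V_\lambda$. The normalizations differ by units that depend only on degrees. We obtain an injection $\Sk_q(\Sigma)\to\mathcal O$ that is multiplicative up to units on homogeneous elements. The moves in Lemma~\ref{lem:double} only introduce units, so $W$ maps to a unit times the quantum invariant of $W^+$.

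Expand this image as $\sum_bc_b(q)\,b$ in the dual canonical basis. By Theorem~\ref{thm:canonical}(a,b), each $c_b$ is, up to a unit, the graded multiplicity of an indecomposable summand of a web module. The graded dimension of the endomorphism ring of that module is a shifted evaluation of a closed web. By the circle, bigon and square relations, its exponents all have the same parity. So the same is true of each multiplicity. Whichever sign relates the grading variable to $q^3$, the coefficients of $c_b$ therefore have a common sign. In particular,
\begin{equation}\label{eq:support}
c_b\ne0\quad\Longrightarrow\quad c_b(1)\ne0,
\end{equation}
and $c_b$ is a unit if $c_b(1)=\pm1$. It follows that a basis web whose function is a cluster variable maps to a unit times the quantum cluster variable. This proves (a).

For (b), choose a seed containing $[U]$. Let $\ell(a)$ be the exponent with which $U$ $q$-commutes with the Laurent monomial $x^a$. This linear function vanishes on every column of the exchange matrix except possibly the column of $U$. After changing its sign if necessary, it is increasing for the dominance order.

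By Lemma~\ref{lem:sum} and \cite{CBS}, $\mathrm{Ext}^1$ vanishes between the generic preprojective modules of $U^+$ and $W^+$. The cluster character formula \cite{GLS12} then shows that the exponents in $[W]$ differ by combinations of columns other than that of $U$. So $\ell$ has a constant value $\ell_0$ on these exponents.

Among the $b$ with $c_b\ne0$, maximize $\ell$ on the largest exponent, and break ties by taking an exponent that is maximal for dominance. This exponent occurs in no other $b$ in the sum. By \eqref{eq:support}, it occurs in $[W]$. Hence $\ell\le\ell_0$ on every exponent of every $b$ in the sum. The same argument with smallest exponents gives $\ell\ge\ell_0$. So $\ell$ is constant on the quantum expansion of $W$, and $W$ $q$-commutes with $U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compat}]
One direction is Theorem~\ref{thm:main}. Conversely, suppose $xy$ is a unit times a basis web. Applying the bar involution shows that $x$ and $y$ $q$-commute. We may assume both are mutable. In a seed containing $x$, the $F$-polynomial of $y$ then cannot involve the variable indexed by $x$. So the compatibility degree of Fu and Gyoda vanishes, and by their theorem \cite{FuG}, $x$ and $y$ lie in a common cluster.
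\end{proof}

\end{document}
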